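\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[Regularity Problem]{The regularity problem for elliptic equations in nondivergence form with Carleson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

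\begin{abstract}
Let $\cL=\A\cdot\nabla^2$ be uniformly elliptic in a Lipschitz graph domain $\Omega\subset\R^{n+1}$, and suppose that
\[
\Big(\osc_{B(X,\delta(X)/2)}\A\Big)^2\frac{dX}{\delta(X)},\qquad \delta(X)=\dist(X,\partial\Omega),
\]
is a Carleson measure, of any size. We characterize the exponents $1<p<\infty$ for which the Dirichlet problem with data in $\dot W^{1,p}$ has nontangential gradient estimates. They form an open interval. Its upper end is determined by the positive solutions that vanish on a boundary ball, and its lower end by the concentration of harmonic measure. In a half-space or a convex domain the interval contains $(\max\{1,n-\alpha\},\infty)$ for some $\alpha>0$, and any given $p$ in this range is admissible if the Lipschitz constant is small. For $n\ge2$ the threshold $n$ cannot be lowered uniformly in the ellipticity, and there is a Lipschitz domain and an operator for which no exponent is admissible. In divergence form, by contrast, the problem is always solvable for $p$ near $1$.
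\end{abstract}
\maketitle

\section{Introduction and Background}

Let $n\ge1$, let $\psi:\R^n\to\R$ satisfy $\|\nabla\psi\|_\infty\le\kappa$, and put $\Omega=\{(x,x_{n+1}):x_{n+1}>\psi(x)\}$. We study the operator
\[
\cL=\A\cdot\nabla^2=\sum_{i,j=1}^{n+1}A_{ij}\partial_i\partial_j ,
\]
where $\A$ is real, symmetric and measurable, and for some $0<\lambda\le1$
\begin{equation}\label{ell}
\lambda|\xi|^2\le\A(X)\xi\cdot\xi\le\lambda^{-1}|\xi|^2,\qquad X\in\Omega,\quad \xi\in\R^{n+1}.
\end{equation}
We identify $\partial\Omega$ with $\R^n$, write $\Delta_r(x)$ for the balls of $\R^n$, and set
\begin{gather*}
X_r(x)=(x,\psi(x)+r),\qquad T_r(x)=\{X_t(y):|y-x|<r,\ 0<t<r\},\\
\Gamma(x)=\{X_t(y):|y-x|<t\},\qquad\delta(X)=\dist(X,\partial\Omega).
\end{gather*}
The Lebesgue average over $E$ is $\avg_E$, and $\osc$ is the essential oscillation.

With measurable coefficients the meaning of the Dirichlet problem has to be specified. Extend $\A$ by the identity and let $\A_j$ be its mollifications. For bounded continuous $f$, the equation $\A_j\cdot\nabla^2u=0$ has a unique bounded solution $u_f^j$ with boundary values $f$. The uniform continuity estimates for these solutions give a subsequence, which we fix, along which $u^j_f$ converges locally uniformly in $\overline\Omega$ for every $f$. We write the limit as
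\[
u_f(X)=\int f\,d\omega^X
\]
and call the probability measures $\omega^X$ the harmonic measure. If $\A$ is continuous in $\Omega$, then $u_f$ is the unique bounded strong solution. In general our results hold for every choice of the subsequence.

\begin{definition}
The matrix $\A$ satisfies the \emph{oscillation condition} if there is $C_\A<\infty$ such that, for all $x\in\R^n$ and $r>0$,
\begin{equation}\label{carl}
\int_{T_r(x)}\Big(\osc_{B(X,\delta(X)/2)}\A\Big)^2\frac{dX}{\delta(X)}\le C_\A r^n .
\end{equation}
\end{definition}

Kenig and Pipher \cite{KP01}, building on \cite{HL}, proved that harmonic measure is an $A_\infty$ weight for divergence form operators with $\delta|\nabla\A|^2$ a Carleson density. Rios replaced the gradient by the oscillation and reached the nondivergence form.

\begin{theorem}[\cite{R}]
In a bounded Lipschitz domain, suppose that $\A$ satisfies the oscillation condition and that the continuous Dirichlet problem for $\cL$ is uniquely solvable. Then the harmonic measure of $\cL$ belongs to $A_\infty$.
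\end{theorem}

The idea of \cite{R} is to average $\A$ over Whitney cubes. The averaged matrix has a Carleson gradient, so one may integrate by parts against it, and what is left over is a Carleson perturbation. Further results on $L^p$ data for nondivergence operators are in \cite{R03,DPP,DW}. We apply the averaging idea to data with one derivative in $L^p$, which are not considered in those papers.

\begin{definition}
For a function $u$ in $\Omega$ let
\[
\cN u(x)=\sup_{X\in\Gamma(x)}\frac1{\delta(X)}\osc_{B(X,\delta(X)/2)}u .
\]
The \emph{regularity problem is solvable in $L^p$}, or $\cR_p$ holds, if
\[
\|\cN u_f\|_{L^p(\R^n)}\le C\|\nabla f\|_{L^p(\R^n)}
\]
for all compactly supported Lipschitz functions $f$.
\end{definition}

\begin{remark}
If $\delta|\nabla\A|$ is bounded, interior estimates make $\cN u$ equivalent, up to the aperture, to the nontangential maximal function of $\nabla u$. If $\A$ has small BMO norm, as in \cite{R}, the same is true with $L^2$ averages of $\nabla u$. Condition \eqref{carl} allows arbitrary measurable coefficients on a single Whitney ball, where even $W^{1,1}$ estimates can fail \cite{LST}. This is why we use the oscillation.
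\end{remark}

The regularity problem for the Laplacian in Lipschitz domains was solved by Verchota \cite{V}, and the theory for divergence form operators began in \cite{KP93}. Dindo\v s, Pipher and Rule \cite{DPR} treated small $C_\A$ and $\kappa$. Smallness was removed by Dindo\v s, Hofmann and Pipher, and independently, in rougher domains, by Mourgoglou, Poggi and Tolsa. Another proof in the half-space is in \cite{F}.

\begin{theorem}[\cite{DHP,MPT}]\label{div}
If $\A$ satisfies \eqref{ell} and \eqref{carl}, the regularity problem for $\operatorname{div}\A\nabla$ in $\Omega$ is solvable in $L^p$ for some $p>1$.
\end{theorem}

The corresponding Neumann statement was recently disproved \cite{M}. For nondivergence operators the closest result we know is the square root estimate of \cite{EHH}, which concerns coefficients independent of the transversal variable and assumes an $A_2$ condition on the adjoint solution. To our knowledge the regularity problem for $\cL$ under \eqref{carl} has been open, even in the half-space. It does not reduce to Theorem \ref{div}. Writing $\cL$ in divergence form creates a drift, and a general Carleson drift destroys the estimate (Remark \ref{drift}). We shall see that the answer is also different.

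\section{Statement of the results}

From now on $\A$ satisfies \eqref{ell} and \eqref{carl}. Fix a smooth $0\le\chi\le1$ that equals $1$ on $\Delta_4(0)$ and is supported in $\Delta_5(0)$. For $\Delta=\Delta_r(x_0)$ put $\chi_\Delta(x)=\chi((x-x_0)/r)$ and
\[
g_\Delta=1-u_{\chi_\Delta},\qquad g^*_\Delta(x)=\sup_{0<s<r}\frac{g_\Delta(X_s(x))}{s}.
\]
Thus $g_\Delta$ is a positive solution that vanishes on $4\Delta$.

\begin{definition}
We say that $\cG_p$ holds if, for every $\Delta=\Delta_r(x_0)$,
\[
\Big(\avg_\Delta\,(g_\Delta^*)^p\Big)^{1/p}\le\frac Cr .
\]
We say that $\cH_p$ holds if, for every such $\Delta$ and every Lipschitz $f$ supported in $\Delta$,
\[
\int|f|\,d\omega^{X_r(x_0)}\le Cr\Big(\avg_\Delta|\nabla f|^p\Big)^{1/p}.
\]
\end{definition}

Both conditions involve only positive solutions. For the Laplacian, $\cG_p$ is the reverse H\"older inequality for the Poisson kernel, and $\cH_p$ is true for all $p>1$. In general $\cG_p$ becomes stronger as $p$ grows, and $\cH_p$ becomes weaker. Our main result says that they are the only obstructions.

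\begin{theorem}\label{main}
Let $\kappa$ and $C_\A$ be arbitrary and $1<p<\infty$. Then
\[
\cR_p\iff\cG_p\ \text{ and }\ \cH_p .
\]
The exponents for which $\cR_p$ holds form an open interval, possibly empty. There is $\alpha=\alpha(n,\lambda,\kappa)\in(0,1)$ such that $\cH_p$ holds for all
\[
p>p_0:=\max\{1,n-\alpha\},
\]
so in this range $\cR_p$ is equivalent to $\cG_p$.
\end{theorem}

In the following cases the criterion can be verified with no restriction on $C_\A$.

\begin{theorem}\label{pos}
\emph{(1)} If $\Omega$ is convex, in particular if it is a half-space, then $\cR_p$ holds for all $p_0<p<\infty$.

\emph{(2)} Let $p_0$ correspond to $\kappa=1$, and let $p_0<p<\infty$. There is $\kappa_0=\kappa_0(n,\lambda,C_\A,p)>0$ such that $\cR_p$ holds whenever $\|\nabla\psi\|_\infty\le\kappa_0$.
\end{theorem}

A weaker estimate holds in every Lipschitz graph domain.

\begin{theorem}\label{weak}
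There is $\theta=\theta(n,\lambda,\kappa,C_\A)>0$ such that, for $p>p_0$ and every Lipschitz $f$ supported in a ball $\Delta$,
\[
\Big(\avg_\Delta\,(\cN u_f)^\theta\Big)^{1/\theta}\le C\Big(\avg_\Delta|\nabla f|^p\Big)^{1/p}.
\]
\end{theorem}

\subsection{Sharpness of the theorems}

Neither the lower bound on $p$ nor the geometric hypotheses of Theorem \ref{pos} can be dropped.

\begin{theorem}\label{sharp}
Let $n\ge2$. In each of the following cases there is a matrix $\A$, smooth in $\Omega$ and satisfying \eqref{ell} and \eqref{carl}, with the stated property.

\emph{(1)} $\Omega=\R^{n+1}_+$, and $\cR_p$ fails for a prescribed $p\in(1,n)$.

\emph{(2)} $\Omega=\{x_{n+1}>-|x_1|\}$, and $\cR_p$ fails for every $p\in(1,\infty)$.
\end{theorem}

So the nondivergence analog of Theorem \ref{div} is false for $n\ge2$. For $n=1$, Theorem \ref{main} reduces it to $\cG_p$ for some $p>1$; we do not decide whether this always holds.

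\begin{remark}\label{drift}
The drifts allowed in \cite{HL,KP01,R} have to be excluded. In the strip $0<t<1/e$ of $\R^{n+1}_+$ let $b(t)=1/(t\log(1/t))$. Then $tb^2\,dx\,dt$ is a Carleson measure. The function $u=x_1+\int_0^t\log\log(1/s)\,ds$ solves $\Delta u+b\,\partial_1u=0$ and has smooth boundary values, but $\partial_tu\to\infty$ at every boundary point.
\end{remark}

\section{Preliminary results}

Implicit constants may depend on $n,\lambda,\kappa,C_\A$, on the exponents, and on the constants in $\cG_p$ and $\cH_p$ when these are assumed. A cube $Q\subset\R^n$ has center $x_Q$ and sidelength $\ell(Q)$, and $X_Q=X_{\ell(Q)}(x_Q)$. The uncentered Hardy--Littlewood maximal operator is $M$.

\begin{lemma}\label{std}
The following hold with constants depending only on $n,\lambda,\kappa$, and on $\theta$ where it appears.

\emph{(1)} Nonnegative solutions satisfy Harnack's inequality. If $f\ge0$ and $\theta>0$ is small, then $(\avg_{T_r(x)}u_f^\theta)^{1/\theta}\lesssim u_f(X_r(x))$.

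\emph{(2)} For every $\theta>0$, the supremum of $|u_f|$ on an interior ball is controlled by its $L^\theta$ average on a larger concentric ball. If $f=0$ on $\Delta_{2r}(x)$, then $\sup_{T_r(x)}|u_f|\lesssim(\avg_{T_{2r}(x)}|u_f|^\theta)^{1/\theta}$.

\emph{(3)} For some $\alpha\in(0,1)$ and all $X,Y\in T_r(x)$,
\[
|u_f(X)-u_f(Y)|\lesssim(|X-Y|/r)^\alpha\Big(\osc_{T_{2r}(x)}u_f+r\|\nabla f\|_{L^\infty(\Delta_{2r}(x))}\Big).
\]

\emph{(4)} If $f_1,f_2\ge0$ are nontrivial and vanish on $\Delta_{2r}(x)$, then in $T_r(x)$
\[
\frac{u_{f_1}}{u_{f_1}(X_r(x))}\approx\frac{u_{f_2}}{u_{f_2}(X_r(x))}\lesssim1 .
\]
If $f$ has any sign and vanishes on $\Delta_{4r}(x)$, then $|u_f|\lesssim g_{\Delta_r(x)}\sup_{T_{4r}(x)}|u_f|$ in $T_{2r}(x)$.

\emph{(5)} We have $\omega^{X_r(x)}(\Delta_r(x))\approx1\approx g_{\Delta_r(x)}(X_r(x))$. If $X\notin T_{4r}(x)$ and $E\subset\Delta_r(x)$, then
\[
\omega^X(\Delta_{2r}(x))\approx\omega^X(\Delta_r(x)),\qquad \omega^X(E)\approx\omega^{X_r(x)}(E)\,\omega^X(\Delta_r(x)).
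\]

\emph{(6)} There is $\varepsilon_0>0$ such that, in any open set where $\osc\A\le\varepsilon_0$, $u_f$ belongs to $W^{2,2n+2}_{\rm loc}$ and solves $\cL u_f=0$ almost everywhere.
\end{lemma}

For coefficients that are smooth in $\Omega$ these facts are known, with constants independent of the smoothness. For (1)--(3) and (6) see \cite[Chapter 9]{GT}. The integral bound in (1) comes from the Harnack chain estimate $u_f(X)\lesssim(r/\delta(X))^Cu_f(X_r(x))$. For (4) and (5) see \cite{B,FGMS,DS}. The comparison in (4) is valid for local solutions, and the last assertion of (4) follows from it and the maximum principle. All these estimates pass from $u_f^j$ to $u_f$. We also apply the maximum and comparison principles to $u_f^j$ and pass to the limit without further comment.

\begin{lemma}\label{open}
\emph{(1)} If $p>1$ and $\cG_p$ holds, then $\cG_{p_1}$ holds for some $p_1>p$.

\emph{(2)} If $p>1$ and $\cH_p$ holds, then $\cH_q$ holds for some $q\in(1,p)$.

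\emph{(3)} There is $\alpha=\alpha(n,\lambda,\kappa)\in(0,1)$ such that $\cH_q$ holds for $q>\max\{1,n-\alpha\}$.
\end{lemma}

\begin{proof}
(1) Let $\Delta$ have radius $r$, and let $\Delta'=\Delta_{r'}(x')\subset2\Delta$ with $r'\le r/4$. Let $x,y\in\Delta'$. For $s<r'$, Lemma \ref{std}(4) and Harnack's inequality give
\[
g_\Delta(X_s(x))/s\lesssim g_\Delta(X_{r'}(x'))\,g^*_{\Delta'}(x)\lesssim r'g^*_\Delta(y)\,g^*_{\Delta'}(x).
\]
For $r'\le s<r$, Harnack's inequality gives $g_\Delta(X_s(x))/s\lesssim g^*_\Delta(y)$. Hence $\avg_{\Delta'}(g_\Delta^*)^p\lesssim\inf_{\Delta'}(g^*_\Delta)^p$. When $r'=r/4$ the same argument and $g_\Delta\le1$ bound the average by $Cr^{-p}$. Gehring's lemma \cite{G} now gives $\cG_{p_1}$.

(2), (3) If $n=1$, then $\sup|f|\le\int|f'|$ and there is nothing to prove. Let $n\ge2$. After scaling, let $R$ be a dyadic cube of sidelength $1$ and $\omega=\omega^{X_R}$. For dyadic $Q\subset R$ put
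\[
w_Q=\omega(Q)\ell(Q)^{1-n},\qquad E_k(q)=\sum_{\ell(Q)=2^{-k}}w_Q^{q'}|Q| ,
\]
where $q'=q/(q-1)$. Telescoping the averages of $f$ and using Poincar\'e's inequality,
\[
\int_R|f-\avg_Rf|\,d\omega\lesssim\sum_{Q\subset R}w_Q\int_Q|\nabla f|\le\|\nabla f\|_{L^q(R)}\sum_kE_k(q)^{1/q'} .
\]
A ball is covered by boundedly many dyadic cubes of comparable size. So $\cH_q$ holds if $E_k(q)$ decays geometrically, uniformly in $R$.

By doubling, a child carries at most a fixed fraction, less than $1$, of the measure of its parent. Thus $\omega(Q)\lesssim\ell(Q)^\alpha$ for some $\alpha\in(0,1)$, and $E_k(q)\lesssim2^{k(q'-1)(n-q-\alpha)}$. This proves (3).

For (2) we test with Riesz potentials, as in \cite{HW}. Let $h\ge0$ be bounded and supported in $R$, and let $Ih=|x|^{1-n}*h$. Let $f$ be the product of $Ih$ and a smooth cutoff equal to $1$ on $R$. The boundedness of the Riesz transforms gives $\|\nabla f\|_p\lesssim\|h\|_p$, and $\cH_p$ applies to $f$ by mollification. Therefore
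\[
\int h\sum_{Q\subset R}w_Q1_Q\,dx\lesssim\int_RIh\,d\omega\lesssim\|h\|_p .
\]
By duality,
\[
\sum_kE_k(p)\le\Big\|\sum_Qw_Q1_Q\Big\|_{p'}^{p'}\lesssim1 .
\]
Apply this to each subcube of generation $k$ and change the pole by Lemma \ref{std}(5). We get $\sum_{j\ge k}E_j(p)\lesssim E_k(p)$, and hence $E_k(p)\lesssim2^{-ck}$ for some $c>0$. Since $w_Q\le2^{k(n-1)}$ in generation $k$, the decay persists for $q<p$ close to $p$.
\end{proof}

We will use Shen's real variable theorem.

\begin{theorem}[{\cite[Theorem 3.2]{S}}]\label{shen}
Let $1<a<b$, $0<c_1<1<c_2$, let $Q_0$ be a cube, and let $H\in L^1(2Q_0)$ and $\Phi\in L^a(2Q_0)$ be nonnegative. Suppose that for each dyadic subcube $Q$ of $Q_0$ with $|Q|\le c_1|Q_0|$ we have $H\le H_Q+R_Q$ on $2Q$, where $H_Q,R_Q\ge0$ and
\begin{gather*}
\avg_{2Q}H_Q\lesssim\sup_{Q'\supset Q}\avg_{Q'}\Phi,\\
\Big(\avg_{2Q}R_Q^b\Big)^{1/b}\lesssim\avg_{c_2Q}H+\sup_{Q'\supset Q}\avg_{Q'}\Phi ,
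\end{gather*}
the suprema being over cubes in $2Q_0$. Then
\[
\Big(\avg_{Q_0}H^a\Big)^{1/a}\lesssim\avg_{2Q_0}H+\Big(\avg_{2Q_0}\Phi^a\Big)^{1/a}.
\]
\end{theorem}

Next we flatten the boundary and average the coefficients. Points of $\R^{n+1}_+$ are written $(x,t)$, and $\nabla$ is the full gradient. Fix an even smooth mollifier supported in the unit ball. For a Lipschitz function $\varphi$ on $\R^n$, let $P\varphi(x,t)$ be its mollification at scale $t$, and put
\[
\beta_\varphi=t|\nabla^2P\varphi|+|\partial_tP\varphi| .
\]
Let $\Lambda=100n$. For $N\ge2$ and a cube $Q$ of sidelength $\ell$ define
\begin{align*}
\widehat T(Q)&=\{|x-x_Q|<\Lambda\ell,\ 0<t<\Lambda\ell\},\\
Z_N(Q)&=\{|x-x_Q|<2^N\Lambda\ell,\ 2^{-N}\ell<t<2^N\Lambda\ell\}.
\end{align*}
Since $\beta_\varphi$ vanishes for affine $\varphi$,
\[
\beta_\varphi(x,t)\lesssim t^{-1}\inf_{a\text{ affine}}\ \avg_{\Delta_t(x)}|\varphi-a|\lesssim\|\nabla\varphi\|_\infty .
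\]
Dorronsoro's theorem \cite{D} says that the square of the middle quantity, times $dx\,dt/t$, is a Carleson measure with norm at most $C\|\nabla\varphi\|_\infty^2$. Summing over dyadic cubes, we obtain
\begin{equation}\label{dor}
\sum_{Q\subset R}|Q|\sup_{Z_N(Q)}\beta_\varphi^2\le C_N\|\nabla\varphi\|_\infty^2|R| .
\end{equation}

Let $\Psi=P\psi$ and $c_0=1+\|\partial_t\Psi\|_\infty$. The Dahlberg--Kenig--Stein map $\rho(x,t)=(x,c_0t+\Psi(x,t))$ is bi-Lipschitz from $\R^{n+1}_+$ onto $\Omega$. Let $\B$ be the matrix $(\nabla\rho)^{-1}(\A\circ\rho)(\nabla\rho)^{-T}$ divided by its last diagonal entry. It is uniformly elliptic. Wherever $u$ is a strong solution, $v=u\circ\rho$ satisfies
\begin{equation}\label{flat}
\B\cdot\nabla^2v=\frac{\B\cdot\nabla^2\Psi}{c_0+\partial_t\Psi}\,\partial_tv .
\end{equation}
Indeed, the only first order term involves $\partial_tv$, because $\rho$ preserves $x$. Its coefficient is determined by the fact that $u=x_{n+1}$ is a solution.

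Following \cite{R}, let $\B^*(X)=\int\B(X+tY)\phi(Y)\,dY$ for $X=(x,t)$, where $\phi\ge0$ is smooth, has integral $1$, and is supported in $B(0,1/10)$. Then $\B^*$ is smooth and uniformly elliptic, $B^*_{n+1,n+1}=1$, and almost everywhere
\begin{equation}\label{aver}
|\B-\B^*|(X)+t|\nabla\B^*(X)|\lesssim\osc_{B(X,t/10)}\B .
\end{equation}
Coefficients and boundary are measured together by
\[
\gamma_N(Q)=\osc_{Z_N(Q)}(\A\circ\rho)+\sup_{Z_N(Q)}\beta_\psi .
\]

\begin{lemma}\label{gam}
For every dyadic cube $R$, we have $\sum_{Q\subset R}\gamma_N(Q)^2|Q|\le C_N|R|$.
\end{lemma}

\begin{proof}
Cover the connected set $Z_N(Q)$ by $C_N$ balls $B_i$ whose radii are a small fixed multiple of their heights. Then $\rho(B_i)\subset B(X,\delta(X)/2)$ for every $X\in\rho(B_i)$. So the square of the oscillation of $\A\circ\rho$ on $Z_N(Q)$, times $|Q|$, is at most $C_N$ times the integral of the density in \eqref{carl} over $\rho(\bigcup B_i)$. These sets have overlap bounded by $C_N$ as $Q$ varies. Now use \eqref{carl} and \eqref{dor}.
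\end{proof}

The last lemma is a form of the integration by parts used in \cite{KP01}.

\begin{lemma}\label{ibp}
Let $\zeta$ be Lipschitz with compact support in $\R^{n+1}_+$, and let $V$ be $C^1$ near its support. For $i\le n$,
\begin{equation}\label{ibp1}
\Big|\iint\zeta\,\partial_iV\Big|\lesssim\iint t|\nabla\zeta||\nabla V| .
\end{equation}
For Lipschitz $\varphi$ and all $i,j\le n+1$,
\begin{equation}\label{ibp2}
\Big|\iint\zeta\,\partial_i\partial_jP\varphi\Big|\lesssim\iint|\nabla\zeta|\,\beta_\varphi .
\end{equation}
\end{lemma}

\begin{proof}
We may take $V$ smooth. Insert $1=\partial_tt$ and integrate by parts, first in $t$ and then in $x_i$. This gives
\[
\iint\zeta\,\partial_iV=\iint t(\partial_i\zeta\,\partial_tV-\partial_t\zeta\,\partial_iV),
\]
and \eqref{ibp1} follows. Taking $V=\partial_jP\varphi$ gives \eqref{ibp2} unless $i=j=n+1$. In that case integrate by parts once in $t$.
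\end{proof}

\section{Proofs of the Theorems}

Put
\[
\cS u(x)=\sup_{s>0}\frac1s\osc_{T_s(x)}u .
\]
The condition \eqref{carl} enters the positive results only through the following estimate for Lipschitz data, which is proved in Section \ref{last}.

\begin{theorem}\label{lip}
There are $C$ and $\varepsilon\in(0,1)$, depending only on $n,\lambda,\kappa,C_\A$, with the following property. If $\|\nabla f\|_\infty\le1$ and $\|f\|_\infty\le r$, then for every ball $\Delta$ of radius $r$ and every $L\ge1$,
\[
|\{x\in\Delta:\cS u_f(x)>L\}|\le CL^{-\varepsilon}|\Delta| .
\]
\end{theorem}

Fix $\theta\in(0,\varepsilon/2)$ small enough for Lemma \ref{std}(1), and define
\[
\cD u_f(x)=\sup_{s>0}\frac1s\Big(\avg_{T_s(x)}|u_f-f(x)|^\theta\Big)^{1/\theta}.
\]
Then $(\cD u_f)^\theta$ is subadditive in $f$, and Lemma \ref{std}(2) gives
\begin{equation}\label{order}
\cN u_f\lesssim\cD u_f\le\cS u_f .
\end{equation}
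We recall that for Lipschitz $f$, $q\ge1$, $\Phi=(M|\nabla f|^q)^{1/q}$, and any ball $\Delta\ni x$ of radius $r$,
\begin{equation}\label{haj}
\begin{gathered}
|f(x)-f(y)|\lesssim|x-y|(\Phi(x)+\Phi(y)),\\
\Big(\avg_\Delta|f-f(x)|^q\Big)^{1/q}\lesssim r\Phi(x).
\end{gathered}
\end{equation}

\begin{lemma}\label{loc}
Let $q>1$ and assume $\cH_q$. If $f$ is Lipschitz and supported in a ball $\Delta$, then
\[
\Big(\avg_\Delta\,(\cD u_f)^\theta\Big)^{1/\theta}\lesssim\Big(\avg_\Delta|\nabla f|^q\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
We use Lipschitz truncation, as in \cite{AF}. Normalize so that $\Delta$ has radius $1$ and the right side is $1$. For large $L$ the closed set $E=\{\Phi\le L\}$ contains $\R^n\setminus2\Delta$, and $|E^c|\lesssim L^{-q}$. By \eqref{haj}, $f|_E$ has an extension $f_1$ with $\|\nabla f_1\|_\infty\lesssim L$. Let $d=\dist(\cdot,E)$. Both $f_1$ and $d$ vanish outside $2\Delta$. We claim that
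\begin{equation}\label{dom}
u_{|f-f_1|}(X_s(x))\lesssim L\,u_d(X_s(x)),\qquad x\in E,\quad s>0 .
\end{equation}

Take a Whitney covering of $E^c$ by balls $\Delta_i=\Delta_{r_i}(x_i)$, $r_i=d(x_i)/100$, with bounded overlap. Let $\varphi_i$ be a subordinate partition of unity with $|\nabla\varphi_i|\lesssim1/r_i$. Apply \eqref{haj} at a point of $E$ nearest to $x_i$. It shows that the gradient of $\varphi_i(f-f_1)$ has $L^q$ average $\lesssim L$ on $\Delta_i$. The point $X=X_s(x)$ lies outside $T_{4r_i}(x_i)$. So Lemma \ref{std}(5) and $\cH_q$ give
\[
\int\varphi_i|f-f_1|\,d\omega^X\lesssim Lr_i\,\omega^X(\Delta_i)\lesssim L\int_{\Delta_i}d\ d\omega^X .
\]
Summing in $i$ proves \eqref{dom}.

At $x\in E$ both $f-f_1$ and $d$ vanish. Lemma \ref{std}(1) and \eqref{dom} therefore give $\cD u_{f-f_1}(x)\lesssim L\,\cS u_d(x)$, and so
\[
\cD u_f\lesssim\cS u_{f_1}+L\,\cS u_d\qquad\text{on }E .
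\]
Theorem \ref{lip}, applied to $f_1/(CL)$ and to $d/C$, now yields
\[
|\{x\in\Delta:\cD u_f(x)>C'L^2\}|\lesssim L^{-q}+L^{-\varepsilon}.
\]
Since $\theta<\varepsilon/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Combine \eqref{order}, Lemma \ref{open}(3) and Lemma \ref{loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\cR_p$. A chain of Whitney balls along a vertical segment gives
\[
|u_f(X_s(x))-f(x)|\lesssim s\,\cN u_f(x).
\]
With $f=\chi_\Delta$ this reads $g_\Delta^*\lesssim\cN u_{\chi_\Delta}$ on $\Delta$, and $\cG_p$ follows. If $f\ge0$ is supported in $\Delta=\Delta_r(x_0)$ and $x\in2\Delta\setminus\Delta$, Harnack's inequality gives
\[
u_f(X_r(x_0))\approx u_f(X_r(x))\lesssim r\,\cN u_f(x).
\]
Taking the $L^p$ average in $x$ proves $\cH_p$.

Conversely, assume $\cG_p$ and $\cH_p$. By Lemma \ref{open}, $\cG_{p_1}$ and $\cH_q$ hold for some $1<q<p<p_1$. Let $f$ be Lipschitz with compact support, and put $u=u_f$ and $\Phi=(M|\nabla f|^q)^{1/q}$. Lemma \ref{loc} shows that $(\cD u)^\theta$ is locally integrable.

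Given a cube $Q$, let $\Delta=\Delta_r(x_0)$ be the ball circumscribed about $2Q$. Write
\[
f=c+f'+f'',\qquad c=\avg_\Delta f,\qquad f'=\chi_{2\Delta}(f-c),
\]
and let $u',u''$ be the solutions with data $f',f''$. Then $f'$ is supported in $10\Delta$, and $f''=0$ on $8\Delta$. Poincar\'e's inequality and Lemma \ref{loc} give
\begin{equation}\label{near}
\avg_\Delta\,(\cD u')^\theta\lesssim\inf_\Delta\Phi^\theta .
\end{equation}
Define $\Theta$ by $\Theta^\theta=\avg_\Delta((\cD u)^\theta+\Phi^\theta)$.

For every $y\in\Delta$, Lemma \ref{std}(2) shows that
\[
\sup_{T_{4r}(x_0)}|u''|^\theta\lesssim r^\theta\cD u''(y)^\theta\le r^\theta\big(\cD u(y)^\theta+\cD u'(y)^\theta\big).
\]
Averaging in $y$, we get $\sup_{T_{4r}(x_0)}|u''|\lesssim r\Theta$. Both parts of Lemma \ref{std}(4) then give
\[
\frac1s\sup_{T_s(x)}|u''|\lesssim\Theta\,rg^*_\Delta(x),\qquad x\in\Delta,\quad s<r .
\]
For $s\ge r$ and $x,y\in\Delta$ we have $T_s(x)\subset T_{3s}(y)$. By \eqref{haj}, these radii contribute at most $C(\cD u(y)+\Phi(x)+\Phi(y))$ to $\cD u(x)$, and we may again average in $y$. Altogether, on $\Delta$,
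\[
(\cD u)^\theta\le C\big[(\cD u')^\theta+\Phi^\theta\big]+C\,\Theta^\theta(1+rg_\Delta^*)^\theta=:H_Q+R_Q .
\]
By \eqref{near} and $\cG_{p_1}$, Theorem \ref{shen} applies to $(\cD u)^\theta$ and $\Phi^\theta$, with $a=p/\theta$ and $b=p_1/\theta$. Thus
\[
\|\cD u\|_{L^p(Q_0)}\lesssim|Q_0|^{1/p}\Big(\avg_{2Q_0}(\cD u)^\theta\Big)^{1/\theta}+\|\Phi\|_p .
\]
If $Q_0$ contains the support of $f$, Lemma \ref{loc} and H\"older's inequality bound the first term by $C\|\nabla f\|_p$. The maximal theorem gives the same bound for the second. Letting $Q_0$ increase to $\R^n$ and using \eqref{order}, we obtain $\cR_p$.

The remaining assertions follow from Lemma \ref{open} and the monotonicity of the two conditions in $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
By Theorem \ref{main} it suffices to verify $\cG_p$.

(1) Let $\Delta$ have radius $r$, let $x\in\Delta$, and put $\bar X=(x,\psi(x))$. Let $B(Y,r)$ touch a supporting hyperplane at $\bar X$ from the side opposite to $\Omega$. For $k=k(n,\lambda)$ large, $w=1-(r/|X-Y|)^k$ is a supersolution of every operator satisfying \eqref{ell}. It is nonnegative in $\Omega$, and $w\gtrsim1$ on $\Omega\cap\partial B(\bar X,r)$. Hence $g_\Delta\lesssim w$ in $\Omega\cap B(\bar X,r)$, and $g_\Delta^*(x)\lesssim1/r$.

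(2) Let $\|\nabla\psi\|_\infty\le\kappa_0\le1/20$. The constants below are those for $\kappa=1$, so they do not depend on $\kappa_0$. We first show that every ball $\Delta$ of radius $r$ satisfies
\begin{equation}\label{most}
|\{x\in\Delta:g^*_\Delta(x)>C_0/r\}|\lesssim\kappa_0^\varepsilon|\Delta| .
\end{equation}
Normalize so that $\Delta=\Delta_1(0)$ and $\psi(0)=0$. By Lemma \ref{std}(1) and (3), $g_\Delta\ge c>0$ on $\Omega\cap\partial T_6(0)$. Put
\[
f=\chi_{2\Delta}\psi-\frac{16\kappa_0}c(1-\chi_\Delta),\qquad z=x_{n+1}-u_f .
\]
The solution $z$ vanishes on $4\Delta$ and is nonnegative on $6\Delta$. It is also nonnegative on the rest of $\partial T_6(0)$, because $x_{n+1}\ge-6\kappa_0$ there and $|u_{\chi_{2\Delta}\psi}|\le10\kappa_0$. So $z\ge0$ in $T_6(0)$. Since $z(X_1(0))\ge1/2$, the comparison principle gives $g_\Delta\lesssim z$ in $T_2(0)$. As $f=\psi$ on $\Delta$, it follows that $g_\Delta^*\lesssim1+\cS u_f$ on $\Delta$. Finally $\|f\|_\infty+\|\nabla f\|_\infty\lesssim\kappa_0$, and Theorem \ref{lip} proves \eqref{most}.

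Now fix $\Delta$, of radius $r$. Consider the dyadic cubes of sidelength comparable to a small multiple of $r$ that meet $\Delta$, together with their descendants. For such cubes let $k(Q)=g_\Delta(X_Q)/\ell(Q)$. Let $R$ be one of them, and let $\Delta_R$ be the concentric ball of radius $2\sqrt n\,\ell(R)$. Lemma \ref{std}(4) gives
\[
k(Q)\lesssim k(R)\,\ell(R)\,g^*_{\Delta_R}(x),\qquad x\in Q\subset R .
\]
By \eqref{most}, for a fixed large $C_1$, the maximal cubes $Q\subset R$ with $k(Q)>C_1k(R)$ have total measure at most $C\kappa_0^\varepsilon|R|$. By Harnack's inequality they satisfy $k(Q)\le C_2k(R)$. Iterating,
\[
|\{x\in\Delta:g^*_\Delta(x)>C_3C_2^j/r\}|\lesssim(C\kappa_0^\varepsilon)^j|\Delta| .
\]
Thus $\cG_p$ holds as soon as $C_2^p\,C\kappa_0^\varepsilon<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We use operators of the radial type introduced in \cite{GS}.

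(1) For $a>0$ let
\[
\A_1=\frac an\,I+\Big(1-\frac an\Big)\frac{X\otimes X}{|X|^2}.
\]
Let $Y_1=x_{n+1}/|X|$. In polar coordinates,
\[
\A_1\cdot\nabla^2(|X|^\sigma Y_1)=(\sigma-1)(\sigma+a)|X|^{\sigma-2}Y_1 .
\]
So $z=x_{n+1}(|X|^{-1-a}-1)$ is a solution in $\R^{n+1}_+$. It vanishes on $|X|=1$ and on the flat boundary away from $0$.

For small $s$ let $f_s=\chi(\cdot/s)$. On the hemisphere $|X|=s$ we have $u_{f_s}\gtrsim1\ge s^az$. By the maximum principle $u_{f_s}\gtrsim s^az$ for $s<|X|<1$. Hence $\cH_p$ would imply $s^a\lesssim s^{n/p-1}$, which is false for $p<n/(1+a)$. Given $p<n$, choose $a$ small. To check \eqref{carl}, note that $|\nabla\A_1|\lesssim1/|X|$, so the density in \eqref{carl} is at most $C/|X|$.

(2) Let $(\varrho,\vartheta)$ be polar coordinates in the $(x_1,x_{n+1})$ plane, chosen so that $\Omega=\{0<\vartheta<3\pi/2\}$. Define $\A_2$ by
\[
\A_2\cdot\nabla^2=\partial_\varrho^2+\tfrac{56}5\big(\varrho^{-1}\partial_\varrho+\varrho^{-2}\partial_\vartheta^2\big)+\sum_{i=2}^n\partial_i^2 .
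\]
The function $z=\varrho^{7/15}\sin(2\vartheta/3)$ is a positive solution that vanishes on $\partial\Omega$, because
\[
\tfrac7{15}\big(\tfrac7{15}-1\big)+\tfrac{56}5\big(\tfrac7{15}-\tfrac49\big)=0 .
\]
Choose $Y\in\partial\Omega$ at distance $10$ from the edge $\{\varrho=0\}$. Let $\A$ be a smooth convex combination of $\A_2$ and of $\A_1$ centered at $Y$, with $a=1/30$. We take it equal to the latter in $B(Y,1)$ and to $\A_2$ outside $B(Y,2)$. The density in \eqref{carl} is at most $C(1/\varrho+1/|X-Y|)$, so \eqref{carl} holds.

The argument in (1) is local and invariant under rotations. It shows that $\cH_p$ fails for $p<30n/31$, and in particular for $p<60/31$. If $\Delta$ is a small ball centered on the edge, the comparison principle gives $g_\Delta\ge cz$ near its center. There $g_\Delta^*(x)\ge c'|x_1|^{-8/15}$, so $\cG_p$ fails for $p\ge15/8$. Since $15/8<60/31$, Theorem \ref{main} excludes every $p$.
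\end{proof}

\section{Proof of Theorem \ref{lip}}\label{last}

We reduce to regions where the Carleson measure is small by a stopping time argument, in the tradition of \cite{LM,HL}. Passing from one region to the next costs a constant factor in the size of the solution. An estimate with a small exponent can absorb these losses.

Let $v=u_f\circ\rho$, and for a dyadic cube $Q$ put
\[
m(Q)=\frac1{\ell(Q)}\osc_{\widehat T(Q)}v .
\]
If $Q$ is a child of $Q'$, then $\widehat T(Q)\subset\widehat T(Q')$, and so $m(Q)\le2m(Q')$.

\begin{lemma}\label{step}
There are $N\ge2$, $K>1$ and $\eta>0$, depending only on $n,\lambda,\kappa$, with the following property. Let $R$ be a dyadic cube, and suppose that $\|\nabla f\|_\infty\le\mu$ and $m(R)\le\mu$. Call \emph{stopping cubes} of $R$ the maximal dyadic cubes $Q\subset R$ for which
\[
\text{\emph{(I)}}\quad\sum_{Q\subset Q'\subset R}\gamma_N(Q')^2>\eta\qquad\text{or}\qquad\text{\emph{(II)}}\quad m(Q)>K\mu .
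\]
Then the stopping cubes that do not satisfy \emph{(I)} have total measure at most $|R|/2$.
\end{lemma}

We first deduce the theorem. Let $R_0$ be a dyadic cube with $\ell(R_0)\approx r$. By the maximum principle $m(R_0)\lesssim1$. Declare $R_0$ the top cube of generation $0$. For each top cube $R$ apply Lemma \ref{step} with $\mu(R)=\max\{1,m(R)\}$. The children of its stopping cubes are the top cubes of the next generation. The \emph{tree} of $R$ consists of the dyadic subcubes of $R$ that are not strictly contained in a stopping cube. The trees partition the dyadic subcubes of $R_0$.

The stopping cubes of $R$ that satisfy (I) have total measure at most
\[
\eta^{-1}\sum_{Q\text{ in the tree of }R}\gamma_N(Q)^2|Q| .
\]
Let $a_j$ be the total measure of the top cubes of generation $j$. Then $a_{j+1}$ is at most $a_j/2$ plus the sum of these bounds over generation $j$. Lemma \ref{gam} gives $\sum_ja_j\le C|R_0|$. Since $a_j$ is nonincreasing, $a_J\le|R_0|/2$ for a fixed $J$. The same holds below every top cube, and therefore $a_j\lesssim2^{-j/J}|R_0|$.

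On the tree of $R$ we have $m\le2K\mu(R)$, and the next top cubes have $\mu\le4K\mu(R)$. So if $x\in R_0$ lies in no top cube of generation $j$, then $m(Q)\lesssim(4K)^j$ whenever $x\in Q\subset R_0$. Moreover $T_s(x)\subset\rho(\widehat T(Q))$ if $x\in Q$ and $s\le\ell(Q)$, while radii $s\gtrsim r$ contribute at most a constant to $\cS u_f$. Hence $\cS u_f(x)\lesssim(4K)^j$ outside a subset of $R_0$ of measure $C2^{-j/J}|R_0|$. Boundedly many cubes $R_0$ cover $\Delta$, and Theorem \ref{lip} follows.\qed

\subsection{Proof of Lemma \ref{step}}

Normalize so that $\mu=1$ and $\ell(R)=1$. We will choose a small $\sigma>0$, then $N=N(\sigma)$, and then
\[
K=2^N/\sigma,\qquad\eta=\min\{\sigma^2,4^{-N}\}.
\]
All implicit constants in this proof depend only on $n,\lambda,\kappa$, and not on $\sigma$ or $N$. Write $\gamma=\gamma_N$.

Let $\cF$ be the family of dyadic subcubes of $R$ that are contained in no stopping cube. Let $\cF'$ be the family of stopping cubes that do not satisfy (I). We may assume that $R\in\cF$, since otherwise $\cF'$ is empty. Every $Q\in\cF\cup\cF'$ has $\gamma(Q)\le\sqrt\eta$, and $m\le2K$ on $Q$ and on its ancestors in $R$. Also
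\begin{equation}\label{small}
\sum_{Q\in\cF}\gamma(Q)^2|Q|\le\eta .
\end{equation}
If $\sigma$ is small, Lemma \ref{std}(6) shows that $v$ is a strong solution of \eqref{flat} in $Z_N(Q)$.

\smallskip\noindent\emph{Step 1: the solution is almost linear at each scale.}
We claim that, if $N$ is large depending on $\sigma$, then for each $Q\in\cF\cup\cF'$ there is $c_Q\in\R$ with
\begin{equation}\label{lin}
|v-f(x_Q)-c_Qt|\le\sigma K\ell(Q)\qquad\text{in }\widehat T(Q).
\end{equation}
If $\ell(Q)\ge2^{-N}$, then $m(Q)\le2^N=\sigma K$ and we take $c_Q=0$.

For the other cubes we argue by compactness. Suppose there are counterexamples with $N\to\infty$, where the operator, the domain and $f$ may vary. Put
\[
v_N(x,t)=\frac{v(x_Q+\ell(Q)x,\ell(Q)t)-f(x_Q)}{K\ell(Q)} .
\]
The bounds on the $N$ ancestors of $Q$ give $|v_N(X)|\lesssim1+|X|$ for $|X|\le2^N$. The boundary values of $v_N$ vanish at $0$ and have Lipschitz constant at most $1/K$, which tends to $0$. By Lemma \ref{std}(3), a subsequence converges locally uniformly in the closed half-space. The limit has linear growth and vanishes on the boundary.

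Since $\gamma(Q)\le2^{-N}$, on each compact subset of the open half-space the oscillation of the rescaled $\B$ and the drift in \eqref{flat} tend to $0$. By the interior $W^{2,2n+2}$ estimates, the limit solves an elliptic equation with constant coefficients and no lower order terms. Liouville's theorem shows that it equals $ct$. This contradicts the failure of \eqref{lin} and proves the claim. Note that $|c_Q|\lesssim K$.

\smallskip\noindent\emph{Step 2: interior estimates.}
Let $F=Pf$ and
\[
h=\frac{v-F}{t}.
\]
For $Q\in\cF$ of sidelength $\ell$, consider the convex regions
\begin{align*}
W_Q&=\{\dist(x,Q)\le4\ell,\ \ell\le t\le4\ell\},\\
W_Q^*&=\{\dist(x,Q)<5\ell,\ \ell/2<t<5\ell\}.
\end{align*}
They have bounded overlap. On the $\ell/4$-neighborhood of $W_Q^*$, which lies in $\widehat T(Q)\cap Z_N(Q)$, we have $\osc\B\lesssim\gamma(Q)$, and the drift in \eqref{flat} is $O(\gamma(Q)/\ell)$. Apply the interior estimates for \eqref{flat} to $v-a$, where $a$ is affine. They give
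\begin{align}
\sup_{W^*_Q}|\nabla(v-a)|&\lesssim\ell^{-1}\sup_{\widehat T(Q)}|v-a|+\gamma(Q)|\nabla a|,\label{int1}\\
\ell\Big(\avg_{W_Q}|\nabla^2v|^2\Big)^{1/2}&\lesssim\ell^{-1}\Big(\avg_{W^*_Q}|v-a|^2\Big)^{1/2}+\gamma(Q)|\nabla a|.\label{int2}
\end{align}
Take $a=f(x_Q)+c_Qt$ in \eqref{int1}, and recall that $\sigma K\ge1$ and $\gamma(Q)\le\sigma$. On $W_Q^*$ we get $h=c_Q+O(\sigma K)$ and $\nabla v=c_Qe_{n+1}+O(\sigma K)$. Since $t\nabla h=\nabla v-\nabla F-he_{n+1}$,
\begin{equation}\label{pt}
|h|+|\nabla v|\lesssim K,\qquad t|\nabla h|\lesssim\sigma K\qquad\text{on }W_Q^* .
\end{equation}
In \eqref{int2} take for $a$ the first order Taylor polynomial of $F$ at a point of $W_Q^*$, plus $t\avg_{W_Q^*}h$. Poincar\'e's inequality for $h$ gives
\begin{equation}\label{hess}
\iint_{W_Q}t|\nabla^2v|^2\lesssim\iint_{W^*_Q}t|\nabla h|^2+|Q|\Big(\sup_{W_Q^*}\beta_f^2+K^2\gamma(Q)^2\Big).
\end{equation}

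\smallskip\noindent\emph{Step 3: the cutoff.}
Fix $k\ge1$, and discard from $\cF$ and $\cF'$ the cubes of sidelength less than $2^{-k}$. The estimates below do not depend on $k$. The function
\[
\tau(x)=\min_{Q\in\cF}\big(\dist(x,Q)+\ell(Q)\big)
\]
is positive and $1$-Lipschitz. Let $\zeta_0$ be smooth and nondecreasing, with $\zeta_0=0$ on $(0,1]$ and $\zeta_0=1$ on $[2,\infty)$. Put
\[
\zeta(x,t)=\zeta_0(t/\tau(x))\,\big(1-\zeta_0(t/2)\big).
\]
This function is Lipschitz with compact support in $\R^{n+1}_+$, and
\begin{equation}\label{cut}
\iint|\nabla\zeta|\lesssim1 .
\end{equation}
If $(x,t)$ is in its support, then $t\le4$, and some $Q\in\cF$ has $\dist(x,Q)+\ell(Q)\le t$. The largest ancestor $Q'$ of $Q$ in $R$ with $\ell(Q')\le t$ satisfies $(x,t)\in W_{Q'}$. So the regions $W_Q$, $Q\in\cF$, cover the support.

Set $\gamma(X)=\sum_{Q\in\cF}\gamma(Q)1_{W_Q}(X)$. By \eqref{aver}, on the support of $\zeta$,
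\[
|\B-\B^*|+t|\nabla\B^*|+\beta_\psi\lesssim\gamma\lesssim\sqrt\eta .
\]
By \eqref{small}, and by \eqref{dor} with $N=2$,
\begin{equation}\label{carls}
\iint\frac{\gamma^2}t\lesssim\eta,\qquad\iint\zeta\,\frac{\beta_f^2}t\lesssim1 .
\end{equation}

Let $J=\iint\zeta t|\nabla h|^2$, which is finite. We claim that
\begin{equation}\label{D}
\iint\zeta t|\nabla^2v|^2\lesssim J+K^2 .
\end{equation}
Sum \eqref{hess} over $\cF$. The terms with $\beta_f$ and $\gamma$ contribute at most $CK^2$. In the remaining term, the cubes with $\zeta\equiv1$ on $W_Q^*$ contribute at most $CJ$. Each of the other cubes contributes at most $CK^2|Q|$, by \eqref{pt}. For such a cube, either $\ell(Q)\approx1$, or there is a ball of radius $\ell(Q)/8$ within distance $5\ell(Q)$ of $Q$ on which $\tau\approx\ell(Q)$. These balls have bounded overlap, so the measures of these cubes sum to at most $C$. This proves \eqref{D}.

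Next we show that
\begin{equation}\label{low}
K^2\sum_{Q\in\cF'}|Q|\lesssim\iint h^2\,\partial_t\zeta+C .
\end{equation}
The negative part of $\partial_t\zeta$ is supported in $\widehat T(R)\cap\{t\ge2\}$, where $|h|\lesssim1$ because $m(R)\le1$. It contributes at most $C$.

Let $Q\in\cF'$ have sidelength $\ell$, so that $\ell\le1/2$. Since $m(Q)>K$, \eqref{lin} forces $|c_Q|\gtrsim K$. If $\sigma$ is small, it follows that $|h|\gtrsim K$ on $Q\times[\ell/4,4\ell]$. The parent of $Q$ is in $\cF$, and each cube of $\cF$ either strictly contains $Q$ or is disjoint from it. So $\ell/4\le\tau(x)\le2\ell$ for $x\in\frac12Q$. For such $x$, the function $\zeta(x,\cdot)$ increases from $0$ to $1$ within $[\ell/4,4\ell]$. The cubes of $\cF'$ are disjoint, and \eqref{low} follows.

\smallskip\noindent\emph{Step 4: the energy identity.}
Since $th=v-F$,
\[
\B^*\cdot\nabla^2(th^2)=2t\,\B^*\nabla h\cdot\nabla h+2h\,\B^*\cdot\nabla^2(v-F).
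\]
Multiply by $\zeta$ and integrate. By ellipticity, for some $c>0$,
\begin{equation}\label{en}
cJ\le I_1+2I_2-2I_3,
\end{equation}
where
\begin{gather*}
I_1=\iint\zeta\,\B^*\cdot\nabla^2(th^2),\\
I_2=\iint\zeta h\,\B^*\cdot\nabla^2F,\qquad I_3=\iint\zeta h\,\B^*\cdot\nabla^2v .
\end{gather*}

In $I_1$ we integrate by parts and use $B^*_{n+1,n+1}=1$:
\[
I_1=-\iint h^2\partial_t\zeta+\sum_{i\le n}\iint\zeta B^*_{i,n+1}\partial_i(h^2)-2\sum_{i,j}\iint th\,\partial_jh\,\partial_i(\zeta B^*_{ij}).
\]
By \eqref{ibp1}, both sums are bounded by a constant times
\[
\iint(t|\nabla\zeta|+\zeta\gamma)|h||\nabla h| .
\]
Using \eqref{pt}, \eqref{cut} and \eqref{carls}, we obtain
\begin{equation}\label{I1}
I_1=-\iint h^2\partial_t\zeta+O\big(\sigma K^2+K\sqrt\eta\,J^{1/2}\big).
\end{equation}
By \eqref{ibp2} and the same bounds,
\begin{equation}\label{I2}
|I_2|\lesssim\iint|\nabla(\zeta h\B^*)|\,\beta_f\lesssim K+J^{1/2}+K\sqrt\eta .
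\end{equation}

For $I_3$ we use the equation. Insert $\partial_tv=h+t\partial_th+\partial_tF$ in \eqref{flat}, and replace $\B$ by $\B^*$ and $c_0+\partial_t\Psi$ by $c_0$. This gives
\begin{gather*}
\B^*\cdot\nabla^2v=c_0^{-1}h\,\B^*\cdot\nabla^2\Psi+E,\\
|E|\lesssim\gamma|\nabla^2v|+\frac\gamma t\big(\gamma K+t|\nabla h|+\beta_f\big).
\end{gather*}
By the Cauchy--Schwarz inequality, \eqref{carls} and \eqref{D},
\[
\iint\zeta|h||E|\lesssim K\sqrt\eta\,(J^{1/2}+K).
\]
The main term has the cancellation expressed by \eqref{ibp2}:
\[
\Big|\iint\zeta h^2\,\B^*\cdot\nabla^2\Psi\Big|\lesssim\iint|\nabla(\zeta h^2\B^*)|\,\gamma\lesssim K^2\sqrt\eta+K\sqrt\eta\,J^{1/2}+K^2\eta .
\]
Hence
\begin{equation}\label{I3}
|I_3|\lesssim K\sqrt\eta\,(J^{1/2}+K).
\end{equation}

Substitute \eqref{I1}--\eqref{I3} in \eqref{en}, and absorb the terms containing $J^{1/2}$ by Young's inequality. Since $\sqrt\eta\le\sigma$ and $\sigma K\ge1$, the result is
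\[
\iint h^2\partial_t\zeta\le C\sigma K^2 .
\]
With \eqref{low} this gives $\sum_{Q\in\cF'}|Q|\le C\sigma$, where $C$ depends only on $n,\lambda,\kappa$. Fix $\sigma$ small enough for the preceding steps and such that $C\sigma\le1/2$. Letting $k\to\infty$ completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{B} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

\bibitem{DS} D. De Silva and O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations \textbf{269} (2020), 2419--2429.

\bibitem{DHP} M. Dindo\v s, S. Hofmann and J. Pipher, \emph{Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions}, J. Funct. Anal. \textbf{285} (2023), 110024.

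\bibitem{DPP} M. Dindo\v s, S. Petermichl and J. Pipher, \emph{The $L^p$ Dirichlet problem for second order elliptic operators and a $p$-adapted square function}, J. Funct. Anal. \textbf{249} (2007), 372--392.

\bibitem{DPR} M. Dindo\v s, J. Pipher and D. Rule, \emph{Boundary value problems for second-order elliptic operators satisfying a Carleson condition}, Comm. Pure Appl. Math. \textbf{70} (2017), 1316--1365.

\bibitem{DW} M. Dindo\v s and T. Wall, \emph{The $L^p$ Dirichlet problem for second-order, non-divergence form operators: solvability and perturbation results}, J. Funct. Anal. \textbf{261} (2011), 1753--1774.

\bibitem{D} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985), 21--31.

\bibitem{EHH} L. Escauriaza, P. Hidalgo-Palencia and S. Hofmann, \emph{On the Kato problem for elliptic operators in non-divergence form}, arXiv:2304.14694.

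\bibitem{FGMS} E. Fabes, N. Garofalo, S. Mar\'in-Malave and S. Salsa, \emph{Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoamericana \textbf{4} (1988), 227--251.

\bibitem{F} J. Feneuil, \emph{An alternative proof of the $L^p$-regularity problem for Dahlberg--Kenig--Pipher operators on $\R^n_+$}, arXiv:2310.00645.

\bibitem{G} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.

\bibitem{GS} D. Gilbarg and J. Serrin, \emph{On isolated singularities of solutions of second order elliptic differential equations}, J. Analyse Math. \textbf{4} (1955/56), 309--340.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, second edition, Springer-Verlag, 1983.

\bibitem{HW} L. I. Hedberg and T. Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier \textbf{33} (1983), 161--187.

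\bibitem{HL} S. Hofmann and J. Lewis, \emph{The Dirichlet problem for parabolic operators with singular drift terms}, Mem. Amer. Math. Soc. \textbf{151} (2001), no. 719.

\bibitem{KP93} C. Kenig and J. Pipher, \emph{The Neumann problem for elliptic equations with non-smooth coefficients}, Invent. Math. \textbf{113} (1993), 447--509.

\bibitem{KP01} C. Kenig and J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. \textbf{45} (2001), 199--217.

\bibitem{LST} N. Q. Le, Q. Sun and H. V. Tran, \emph{Unbounded variation solutions for uniformly elliptic equations in nondivergence form in dimension three}, arXiv:2608.13380.

\bibitem{LM} J. Lewis and M. Murray, \emph{The method of layer potentials for the heat equation in time-varying domains}, Mem. Amer. Math. Soc. \textbf{114} (1995), no. 545.

\bibitem{M} M. Mourgoglou, \emph{On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space}, arXiv:2611.24808.

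\bibitem{MPT} M. Mourgoglou, B. Poggi and X. Tolsa, \emph{Solvability of the Poisson--Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem}, J. Eur. Math. Soc. (2025).

\bibitem{R03} C. Rios, \emph{The $L^p$ Dirichlet problem and nondivergence harmonic measure}, Trans. Amer. Math. Soc. \textbf{355} (2003), 665--687.

\bibitem{R} C. Rios, \emph{The Dirichlet problem for elliptic equations in divergence and nondivergence form with singular drift term}, arXiv preprint, October 2005.

\bibitem{S} Z. Shen, \emph{The $L^p$ boundary value problems on Lipschitz domains}, Adv. Math. \textbf{216} (2007), 212--254.

\bibitem{V} G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. \textbf{59} (1984), 572--611.

\end{thebibliography}
\end{document}
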